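# Universality of the stationary measure of the open KPZ equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stationary measure of the open KPZ equation is the scaling limit of the steady state for a general class of weakly asymmetric lattice gases between two reservoirs. The bulk dynamics has finite range and preserves Bernoulli measures. It need not be integrable, attractive or of gradient type. For all real boundary parameters, the steady state is close in total variation to a Bernoulli measure reweighted by an explicit functional of the height function. The stationary dynamics converges as well. The proof combines an energy estimate, homogenization of the generator, and a uniqueness theorem for the limiting Fokker–Planck equation.

## 1. Introduction

The open KPZ equation with nonlinearity $\beta\ne0$ and boundary parameters $u,v\in\mathbb R$ is
$$\partial_tH=\tfrac12\partial_x^2H+\tfrac\beta2(\partial_xH)^2+\xi,\qquad \partial_xH(t,0)=u,\quad \partial_xH(t,1)=-v.\tag{1.1}$$
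Here $\xi$ is space-time white noise, and solutions are understood in the Hopf–Cole sense [CS, P1]. Rescaling turns (1.1) into the equation with $\beta=1$ on an interval of length $\beta^2$.

Corwin and Knizel [CK] constructed stationary measures for the increments $H(t,\cdot)-H(t,0)$ and characterized them when $u+v\ge0$. The stationary measure is now known to be unique [KM, P2] and explicit for all $u,v$ [BKWW, BLD, BCY, Hi, DGR, SY]. It is the measure $\mu_{\beta,u,v}$ whose density with respect to Wiener measure on $C([0,1])$ is
$$\mathcal R(H)=\frac1Z\,\mathbb E_B\bigg[\Big(\int_0^1e^{-\beta(H(x)-B(x))}dx\Big)^{-(u+v)/\beta}e^{-v(H(1)-B(1))}\bigg],\tag{1.2}$$
where $B$ is a standard Brownian motion and $Z$ is a normalizing constant.

The microscopic derivations of (1.2) go through special models, such as open ASEP with its matrix product ansatz [DEHP]. The measure is expected to be universal: it should describe the steady state of a weakly driven lattice gas near the triple point of its phase diagram, whatever the microscopic rules. We prove this for a large class of lattice gases whose steady states are not known explicitly.

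### 1.1 Lattice gases

Fix $R\ge1$ and let $\Lambda=\{0,\dots,R\}$. Let $\mathsf S$ and $\mathsf A$ be real matrices indexed by $\{0,1\}^\Lambda$. Their rows sum to zero, and they vanish between configurations with different numbers of particles. Write $\mathsf S_x,\mathsf A_x$ for their action on the window $x+\Lambda$, and put $S=\sum_x\mathsf S_x$ and $A=\sum_x\mathsf A_x$. The bulk generator is $S+\varepsilon A$.

Let $\nu_\rho$ be the Bernoulli product measure of density $\rho$, and let $Q=\sum_yy\eta_y$. The *flux* is the polynomial $j(\rho)=\nu_\rho[\mathsf AQ]$.

**Assumption 1.1.**

- (a) $\mathsf S$ is a symmetric Markov generator, irreducible on each set of configurations with a given number of particles. For small $\varepsilon>0$, $\mathsf S+\varepsilon\mathsf A$ is a Markov generator.
- (b) $A$ preserves Bernoulli measures, in the sense that $\sum_{\eta'}\mathsf A(\eta',\eta)=\kappa(\eta_0,\dots,\eta_{R-1})-\kappa(\eta_1,\dots,\eta_R)$ for some function $\kappa$.
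- (c) There is $\rho_*\in(0,1)$ with $j'(\rho_*)=0$ and $j''(\rho_*)\neq0$.

For example, $S$ may exchange $\eta_x$ and $\eta_{x+1}$ at any positive rate depending on finitely many other nearby sites. Such dynamics are generically not of gradient type. Longer jumps and simultaneous jumps of several particles are also allowed.

Put $\nu_*=\nu_{\rho_*}$ and $\chi=\rho_*(1-\rho_*)$. If $\eta'$ is a rearrangement of $\eta$ inside $\Lambda$, write $\nabla U=U(\eta')-U(\eta)$. For functions of such pairs define
$$\langle\!\langle\zeta,\zeta'\rangle\!\rangle=\tfrac12\nu_*\Big[\sum_{\eta'\ne\eta}\mathsf S(\eta,\eta')\,\zeta\,\zeta'\Big].$$
For a local function $\psi$, let $\Gamma_\psi$ be the formal sum of its translates. The diffusivity $D$ is given by the Green–Kubo formula
$$\chi D=\inf_\psi\,\langle\!\langle\nabla Q+\nabla\Gamma_\psi,\nabla Q+\nabla\Gamma_\psi\rangle\!\rangle.\tag{1.3}$$
It is positive, as we check in Section 5.2.

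### 1.2 Reservoirs and scaling

The *canonical* open system on $\{1,\dots,N\}$ with reservoir densities $\rho_\pm$ is defined as in [Li]. Its generator $L_N^0f$ is the average of $(S+\varepsilon A)f$ over independent Bernoulli variables outside the interval, of density $\rho_-$ on the left and $\rho_+$ on the right. It has the form
$$L_N=\sum_{x=1}^{N-R}(\mathsf S_x+\varepsilon\mathsf A_x)+\mathsf B_-+\mathsf B_+,\tag{1.4}$$
where $\mathsf B_\pm=\mathsf B^0_\pm$ are Markov generators on the $R$ sites nearest each end. We allow other such generators too.

**Assumption 1.2.** The parameters depend on $N$, and as $N\to\infty$:

- (a) $\varepsilon\sqrt N\to\lambda>0$, $\ \sqrt{N/\chi}\,(\rho_--\rho_*)\to u$, and $\sqrt{N/\chi}\,(\rho_+-\rho_*)\to-v$.
- (b) The rates of $\mathsf B_\pm$ are bounded. Those that exceed some fixed positive constant already make each of $\mathsf B_\pm$ irreducible. Moreover $\nu_{\rho_\pm}(\mathsf B_\pm-\mathsf B_\pm^0)=O(1/N)$.

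The canonical reservoirs satisfy (b). Let $\pi_N$ be the unique stationary law of $L_N$. Define
$$H_N(x)=\frac1{\sqrt{\chi N}}\sum_{y=1}^{Nx}(\eta_y-\rho_*),\qquad \beta=-\frac{\lambda\sqrt\chi\,j''(\rho_*)}{2D},\tag{1.5}$$
with $H_N$ interpolated linearly.

### 1.3 Statement of the main result

**Theorem 1.3.** *Under Assumptions 1.1 and 1.2, the following hold for all $u,v\in\mathbb R$.*

1. **Steady state.** *As $N\to\infty$,*
$$\sum_{\eta\in\{0,1\}^N}\big|\pi_N(\eta)-\nu_*(\eta)\,\mathcal R(H_N)\big|\longrightarrow0.\tag{1.6}$$
*In particular, the law of $H_N$ under $\pi_N$ converges to $\mu_{\beta,u,v}$ in $C([0,1])$.*

2. **Dynamics.** *Start from $\pi_N$ and speed up time by $N^2/(2D)$. The finite-dimensional distributions of the $C([0,1])$-valued process $H_N$ converge. The limit depends only on $(\beta,u,v)$, so it is the same as for open ASEP. For $\beta=1$ it is the stationary increment process of the Hopf–Cole solution of (1.1).*

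3. **Stronger asymmetry.** *Suppose $j''(\rho_*)<0$ and the reservoirs are canonical. Let $\beta_N$ be given by (1.5) with $\varepsilon\sqrt N$ in place of $\lambda$. If $\beta_N\to\infty$ sufficiently slowly, the law of $H_N$ under $\pi_N$ converges to the measure with Wiener density proportional to*
$$\mathbb E_B\big[e^{(u+v)\min(H-B)-v(H(1)-B(1))}\big].$$

The measure in part (3) is the one proposed in [BLD] as the stationary measure of the KPZ fixed point on an interval. When $\rho_*=1/2$, part (1) also shows that $\pi_N$ is within $o(1)$ in total variation of the steady state of open ASEP with the same $(\beta,u,v)$.

The closest earlier results are of three kinds.

- Hydrostatic limits of boundary driven systems were proved in [ELS] and, without the gradient condition, in [KLO]. Gaussian steady state fluctuations for symmetric exclusion were obtained in [LMO].
- The energy solution method derives the KPZ equation from gradient systems in a known equilibrium [GJ]. With reservoirs, it was carried out for ASEP at $u=v=0$, where the steady state is a product measure [GPS].
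- Yang derived the open KPZ equation from perturbations of open ASEP that retain an approximate Hopf–Cole transform [Y1, Y2], and the half-space equation from a class of SPDEs [Y3]. In [Y2] the bulk is ASEP, the reservoirs depend on the configuration, and the stationary measures are shown to converge. Those reservoirs need not satisfy our Assumption 1.2(b).

We know of no earlier identification of the limiting steady state for a general bulk dynamics. Nor do we know an earlier KPZ equation limit for a lattice gas whose symmetric part is not of gradient type. Our theorem does not cover fixed asymmetry, or bulk dynamics that fail to preserve Bernoulli measures.

**Outline.** Section 2 describes the ideas. Section 3 sets up the function spaces, and Section 4 proves the energy estimate. Section 5 identifies the limit of the generator. Section 6 proves uniqueness for the limiting equation, and Section 7 proves Theorem 1.3.

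**Notation.** A local function $V$ has translates $V_x$ and mean $\bar V(\rho)=\nu_\rho[V]$. Gradients in the window $x+\Lambda$ are written $\nabla_x$. A small parameter $w$ is introduced in Section 3. The constants $c_0,C_0$ do not depend on $w$, while $C$ and $O(\cdot)$ may. Always $N$ is large, depending on $w$. We put $\mathcal L_N=N^2L_N/(2D)$.

## 2. Key ideas in proving Theorem 1.3

We study the density $f_N$ of $\pi_N$ with respect to a product measure whose profile joins the two reservoir densities.

**Energy estimate.** The slope of the profile produces a quadratic term that can overwhelm the dissipation. We confine the slope to two layers of width $w$ next to the reservoirs, where the dissipation is of order $w^{-2}$ and the slope only of order $w^{-1}$. This is Hopf's background flow device from fluid mechanics [Ho]. It bounds $f_N$ in a Sobolev space for all $u,v$. The summation by parts used here follows Jara and Menezes [JM].

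**Limit of the generator.** The Fourier–Walsh coefficients of $f_N$ converge to the Wiener chaos kernels of a limit $f$. In these coordinates the second order Boltzmann–Gibbs principle of [GJ] becomes a trace theorem. The symmetric part is homogenized by the non-gradient method of Varadhan and Quastel [V, Q]. We need only a one-dimensional version, which we prove. Test functions are supported away from the boundary, so no boundary renormalization has to be computed.

**Uniqueness.** The limiting equation depends only on $(\beta,u,v)$ and the profile. We prove uniqueness by truncating the chaos expansion, in the spirit of the graded sector condition [SVY] and of Gubinelli and Perkowski's construction of the Burgers generator [GP]. Since open ASEP belongs to our class, its known limit identifies the solution. This is the only use of integrability.

## 3. Fourier coefficients and compactness

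### 3.1 The reference measure

Fix a smooth $b:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $w\in(0,1/4)$ put
$$m(x)=u\,b(x/w)-v\,b((1-x)/w).$$
Define $m_N$ in the same way, with $u,v$ replaced by their prelimits in Assumption 1.2(a). Let $\nu$ be the product measure on $\{0,1\}^{\mathbb Z}$ with densities $\rho_x=\rho_*+\sqrt{\chi/N}\,m_N(x/N)$. Write $E$ for its expectation and $\|\cdot\|$ for the norm of $L^2(\nu)$.

Call a function *interior* if it depends only on $\eta_1,\dots,\eta_N$. Since $\rho_x=\rho_\pm$ outside the interval, interior functions satisfy
$$E[g\,L_N^0f]=E[g\,(S+\varepsilon A)f].\tag{3.1}$$
If $\eta'$ is a rearrangement of $\eta$ in $x+\Lambda$, conservation of particles gives
$$\nu(\eta')/\nu(\eta)=1+N^{-3/2}\theta_x\nabla_xQ+O(N^{-5/2}).\tag{3.2}$$
Here $N^{-3/2}\theta_x$ is the increment of $\log(\rho/(1-\rho))$ from $x$ to $x+1$. Thus $\theta_x=\chi^{-1/2}m'(x/N)+o(1)$, $\ |\theta_x|\le C_0/w$, and $\theta_{x+1}-\theta_x=O(1/N)$. Also $\theta_x=0$ unless $x$ is within $wN+1$ of an end.

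The symmetry of $\mathsf S$ gives
$$-E[f\,\mathsf S_xg]=\tfrac12E\sum_{\eta'\neq\eta}\mathsf S_x(\eta,\eta')\,\nabla_x^\nu f\,\nabla_xg,\qquad \nabla^\nu_xf:=f(\eta')\frac{\nu(\eta')}{\nu(\eta)}-f(\eta).\tag{3.3}$$

### 3.2 Coefficients

Let $\omega_x=(\eta_x-\rho_x)/\sqrt{\rho_x(1-\rho_x)}$. The products $\omega_J=\prod_{x\in J}\omega_x$, for finite $J\subset\mathbb Z$, form an orthonormal basis. Put $\hat f(J)=E[f\omega_J]$. For interior $f$ this vanishes unless $J\subset\{1,\dots,N\}$.

Let $\sigma_z$ be the transposition of $z$ and $z+1$, and also the unitary map $\omega_J\mapsto\omega_{\sigma_zJ}$. For interior $f$ define
$$\mathcal D(f)=N^2\sum_z\|\sigma_zf-f\|^2,\qquad \|f\|_1^2=\|f\|^2+\mathcal D(f).$$
When $\rho_z=\rho_{z+1}$, the map $\sigma_z$ is the exchange of $\eta_z$ and $\eta_{z+1}$. In general the two differ by $O(N^{-3/2})$ in operator norm. So, with $\|\nabla_xf\|^2=E\sum_{\eta'}|\nabla_xf|^2$,
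$$c_0\mathcal D(f)-C\|f\|^2\le N^2\sum_x\|\nabla_xf\|^2\le C\|f\|_1^2.\tag{3.4}$$

Let $d_x^2=\sum_{J\ni x}|\hat f(J)|^2$. Then $d_0=0$ and $d_{z+1}\le d_z+\|\sigma_zf-f\|$. Hence $d_x^2\le x\mathcal D(f)/N^2$, and
$$\sum_{x=1}^nd_x^2\le(n/N)^2\,\mathcal D(f).\tag{3.5}$$
The same holds at the right end. Taking $n=N$ gives $\sum_J|J||\hat f(J)|^2\le\mathcal D(f)$.

A local function has a finite expansion $V_x=\sum_Jv_J(x)\omega_{J+x}$, with coefficients smooth in the nearby densities. Let $v_J[\rho]$ be the coefficients for the constant profile $\rho$. Expanding $\bar V$ around $\rho$, we get
$$v_J(x)=v_J[\rho_x]+O(N^{-3/2}),\qquad\sum_{|J|=k}v_J[\rho]=(\rho(1-\rho))^{k/2}\,\frac{\bar V^{(k)}(\rho)}{k!}.\tag{3.6}$$

### 3.3 The Gaussian space

Let $X$ be white noise on $[0,1]$, with expectation $\mathbb E$. Let $\mathbb F$ be its $L^2$ space, with the bilinear pairing $\langle f,g\rangle=\mathbb E[fg]$. Write $a_x$ for the Malliavin derivative, $a(g)=\int g(x)a_x\,dx$, and $a_x'=\partial_xa_x$.

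Let $\mathbb H$ consist of those $f\in\mathbb F$ whose chaos kernels $\varphi_k$ lie in $H^1_0((0,1)^k)$ and satisfy
$$\|f\|_1^2:=\|f\|^2+\int_0^1\|a_x'f\|^2dx=\sum_kk!\big(\|\varphi_k\|^2+\|\nabla\varphi_k\|^2\big)<\infty.$$

The map $\omega_J\mapsto\prod_{x\in J}X(\sqrt N\,\mathbf 1_{((x-1)/N,x/N]})$ embeds the interior functions isometrically in $\mathbb F$. We write $f_N\to f$ when the images converge in $\mathbb F$.

An *exponential* is a function $F=e^{\mathrm iX(G)}$ with real $G\in C_c^\infty(0,1)$. Its lattice version is
$$F_N=\exp\Big(\frac{\mathrm i}{\sqrt{\chi N}}\sum_xG(x/N)(\eta_x-\rho_x)\Big).$$
Linear combinations of exponentials are called trigonometric polynomials. They are dense in $\mathbb F$. By Fejér's theorem, the nonnegative ones are dense among nonnegative functions.

**Lemma 3.1.**

1. *If $\|f_N\|_1$ is bounded, then along a subsequence $f_N\to f\in\mathbb H$, with $\|f\|_1\le\liminf\|f_N\|_1$.*
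2. *If $f_N\to f$, then $f_NF_N\to fF$ for every exponential $F$. If also $f_N\ge0$, then $f\ge0$.*

*Proof.* (1) By (3.5), degrees above $k$ carry squared norm at most $C/k$. So it suffices to treat one degree $k$.

Shift the $i$-th smallest element of $J$ down by $i-1$. This identifies $k$-subsets with weakly increasing $k$-tuples. Extend $N^{k/2}\hat f_N/k!$ symmetrically to $\mathbb Z^k$. The result vanishes outside $\{1,\dots,N\}^k$. Each edge of $\mathbb Z^k$ corresponds to a move $J\to\sigma_zJ$, and each move arises at most $k!$ times. So $k!$ times the rescaled Dirichlet energy is at most the degree $k$ part of $\mathcal D(f_N)$.

The discrete Rellich theorem gives an $L^2$ limit in $H^1(\mathbb R^k)$ that is supported in the unit cube, and hence lies in $H^1_0$. The shifts do not affect this limit. The norm bound follows by lower semicontinuity.

(2) The coefficients of $F_N$ factor over sites. Its kernels converge to $e^{-\|G\|^2/2}(\mathrm iG)^{\otimes k}/k!$, which are those of $F$. Both norms equal one, so $F_N\to F$. Products of exponentials are exponentials, so $f_NF_N$ converges weakly to $fF$. The norms converge because $|F_N|=1$. For positivity, test against nonnegative trigonometric polynomials. ∎

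## 4. The energy estimate

**Lemma 4.1.** *Let $Y_i$ be centered functions of pairwise disjoint subsets of $\{1,\dots,n\}$. For interior $f$,*
$$\Big\|f\sum_iY_i\Big\|\le2\Big(\sum_i\|Y_i\|_\infty^2\Big)^{1/2}\Big(\|f\|+\frac nN\mathcal D(f)^{1/2}\Big).$$

*Proof.* Let $E_i$ average over the $i$-th subset. Put $y_i=\|Y_i\|_\infty$ and $\delta_i=\|f-E_if\|$. By (3.5), $\sum\delta_i^2\le(n/N)^2\mathcal D(f)$. Clearly $\|\sum Y_i(f-E_if)\|\le\sum y_i\delta_i$. For $i\ne k$, centering gives
$$E[Y_iE_if\cdot Y_kE_kf]=E\big[Y_iE_i(f-E_kf)\cdot Y_kE_k(f-E_if)\big].$$
The right side is at most $y_iy_k\delta_i\delta_k$ in absolute value. Hence $\|\sum Y_iE_if\|^2\le\|f\|^2\sum y_i^2+(\sum y_i\delta_i)^2$. Apply Cauchy–Schwarz. ∎

**Proposition 4.2.** *If $w$ is small enough, then for all real interior $f$,*
$$-E[f\,\mathcal L_Nf]\ge c_0\mathcal D(f)-C\|f\|^2.\tag{4.1}$$

*Proof.* We have
$$-E[fL_Nf]=\tfrac12E\sum_{\eta'}L_N(\eta,\eta')(f(\eta')-f(\eta))^2-\tfrac12E[L_N(f^2)].$$
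By the irreducibility assumptions and (3.4), $N^2$ times the first term is at least $c_0\mathcal D(f)-C\|f\|^2$. It therefore suffices to prove
$$N^2\big|E[L_N(f^2)]\big|\le C_0w\,\mathcal D(f)+C\|f\|\,\|f\|_1.\tag{4.2}$$
By (3.1), the expectation splits into contributions from $\mathsf B_\pm-\mathsf B_\pm^0$, from $S$, and from $\varepsilon A$.

**Step 1: the reservoirs.** By Assumption 1.2(b), $E[(\mathsf B_--\mathsf B_-^0)(f^2)]=E[f^2\phi]$, where $\phi$ is a centered function of the first $R$ sites and $\phi=O(1/N)$. Let $\Pi$ average over those sites. Then
$$|E[f^2\phi]|=|E[(f^2-(\Pi f)^2)\phi]|\le CN^{-2}\|f\|\,\mathcal D(f)^{1/2}$$
by (3.5). The right end is the same.

**Step 2: the symmetric part.** Use (3.3) with the pair $(1,f^2)$, together with (3.2) and (3.4). This gives
$$N^2|E[S(f^2)]|\le CN^{1/2}\sum_x\|f\|\|\nabla_xf\|\le C\|f\|\|f\|_1.$$

**Step 3: the asymmetric part.** Sum over the windows with $-R\le x\le N+1$. Assumption 1.1(b) and (3.2) give $E[A(f^2)]=E[f^2\mathcal V]$, where
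$$\mathcal V=\kappa_{-R}-\kappa_{N+2}+N^{-3/2}\sum_x\theta_xV_x+O(N^{-3/2}),\qquad V=\sum_{\eta'}\mathsf A(\eta',\eta)\nabla Q.$$
Note that $\bar V=-j$. Taking $f=1$ shows that $E\mathcal V=0$, so we may center each term of $\mathcal V$. The two $\kappa$ terms are independent of $f$ and drop out. Since $\varepsilon\sqrt N$ is bounded, it remains to bound $\sum_x\theta_xE[f^2(V_x-EV_x)]$ by the right side of (4.2).

Expand $V_x$ in the $\omega_J$. Monomials containing an exterior site contribute nothing.

In degree one, (3.6) and $j'(\rho_*)=0$ show that the total coefficient of each $\omega_z$ is $O(N^{-1/2})$. Lemma 4.1 with $n=N$ bounds this part by $C\|f\|\|f\|_1$.

The rest is a bounded number of sums, each supported in one boundary layer. At the left end such a sum is
$$T=\sum_{x=1}^nt_x\,\omega_{J+x},\qquad |J|\ge2,\quad\min J=0,\quad|t_x|\le C_0/w,\quad n+R\le2wN.$$
Write $\omega_x=\omega_0+\sum_{z=0}^{x-1}M_z$, with $M_z=\omega_{z+1}-\omega_z$. The term $\omega_0$ contributes nothing, so
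$$E[f^2T]=\sum_{z=0}^{n-1}E[f^2M_zT_z],\qquad T_z=\sum_{x>z}t_x\,\omega_{(J\setminus\{0\})+x}.$$
The function $T_z$ depends only on sites beyond $z+1$, so it commutes with $\sigma_z$. As multiplication operators, $\sigma_zM_z\sigma_z=-M_z+O(N^{-3/2})$. Comparing $f$ with $\sigma_zf$ therefore gives
$$|E[f^2M_zT_z]|\le\big(C_0\|\sigma_zf-f\|+CN^{-3/2}\|f\|\big)\|T_zf\|.$$
Split $T_z$ according to $x$ modulo $R+1$ and apply Lemma 4.1. We get $\|T_zf\|\le C_0w^{-1}\sqrt n\,(\|f\|+w\mathcal D(f)^{1/2})$. Summing over $z$ with Cauchy–Schwarz, and using $n\le2wN$,
$$|E[f^2T]|\le C_0\big(\mathcal D(f)^{1/2}+C\|f\|\big)\big(\|f\|+w\,\mathcal D(f)^{1/2}\big).$$
At the right end, move the largest element of $J$ to the right instead. This proves (4.2). ∎

**Corollary 4.3.** *The densities $f_N=d\pi_N/d\nu$ satisfy $\sup_N\|f_N\|_1<\infty$.*

*Proof.* Stationarity gives $E[f_N\mathcal L_Nf_N]=0$, so $\mathcal D(f_N)\le C\|f_N\|^2$. Suppose $\|f_N\|\to\infty$ along a subsequence. By Lemma 3.1, a further subsequence of $f_N/\|f_N\|$ converges to a nonnegative function of norm one and mean zero. This is impossible. ∎

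## 5. The limit of the generator

For $f\in\mathbb H$ and an exponential $F$, define
$$\begin{aligned}\mathcal E(f,F)=\frac12\int_0^1\Big\{&\langle a_x'f,a_x'F\rangle+(m'+\beta m^2)\langle f,a'_xF\rangle\\&+\beta\big[\langle a_x^2f,a_x'F\rangle-\langle a_x'f,a_x^2F\rangle\big]+\beta\big[2m\langle a_xf,a_x'F\rangle-m'\langle f,a_x^2F\rangle\big]\Big\}dx.\end{aligned}\tag{5.1}$$
The pairings are taken chaos by chaos. They converge because of the following bounds for $g\in\mathbb H$ in the $k$-th chaos:
$$\|a_xg\|^2\le x\|g\|_1^2,\qquad\int_0^1\|a_x^2g\|^2dx\le\int_0^1\!\!\int_0^1\|a_xa_z'g\|^2dx\,dz\le k\|g\|_1^2.\tag{5.2}$$
Both follow from $a_x=\int_0^xa_z'\,dz$. The form $\mathcal E$ involves the lattice gas only through $\beta$ and $m$.

**Proposition 5.1.** *Suppose that $\|f_N\|_1$ is bounded, that $-\mathcal L_N^*f_N=\phi_N$ in $L^2(\nu)$, and that $f_N\to f$ and $\phi_N\to\phi$. Then $\mathcal E(f,F)=\langle\phi,F\rangle$ for every exponential $F$.*

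Throughout this section fix $F=e^{\mathrm iX(G)}$ and put $\Phi_N=f_NF_N$. By Lemma 3.1 and (3.4), $\Phi_N\to\Phi=fF$ and $\|\Phi_N\|_1$ is bounded. We write $g_x=g(x/N)$ for a smooth function $g$. We use the law of large numbers in the form $N^{-1}\sum g_xV_x\to\bar V(\rho_*)\int g$ in $L^2(\nu)$.

### 5.1 Replacement of local functions

**Lemma 5.2.** *Let $g\in C_c^\infty(0,1)$.*

1. *If $|J|\ge2$, then $\sum_x|\hat\Phi_N(J+x)|$ is bounded. The sum $\sum_xg_x\hat\Phi_N(J+x)$ converges to $\int g\,\mathbb E[a_x^2\Phi]\,dx$ if $|J|=2$, and to $0$ if $|J|\ge3$.*
2. *If $\int g=0$ and $V$ is local with $\bar V'(\rho_*)=0$, then*
$$\sum_xg_xE[\Phi_NV_x]\to\frac\chi2\bar V''(\rho_*)\int g\,\mathbb E\big[(a_x^2+2ma_x+m^2)\Phi\big]dx.$$

*Proof.* (1) Let $\ell=\lfloor\delta N\rfloor$. For $0\le i,k<\ell$, let $J^{i,k}$ be $J$ with its smallest element moved $i$ steps left and its largest moved $k$ steps right. Pass from $J+x$ to $J^{i,k}+x$ by single steps, moving the smallest element first.

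In the first stage, the edges used are distinct as $x$ and the step vary. In the second stage the same is true for each fixed $i$. Cauchy–Schwarz gives
$$\sum_x\Big|\hat\Phi_N(J+x)-\ell^{-2}\sum_{i,k}\hat\Phi_N(J^{i,k}+x)\Big|\le C\sqrt{N\ell}\;N^{-1}\mathcal D(\Phi_N)^{1/2}\le C\sqrt\delta.$$
For fixed $i$, the sets $J^{i,k}+x$ are distinct. So the averaged terms have absolute sum at most $C\sqrt{N/\ell}$, which proves boundedness.

If $|J|\ge3$, all the sets $J^{i,k}+x$ are distinct. The averaged terms then have absolute sum at most $C\sqrt N/\ell\to0$.

If $|J|=2$, their sum against $g_x$ converges to
$$\int g(x)\,\delta^{-2}\int_0^\delta\!\!\int_0^\delta\mathbb E[a_{x-s}a_{x+t}\Phi]\,ds\,dt\,dx.$$
The second kernel of $\Phi$ lies in $H^1$, so this tends to the asserted trace as $\delta\to0$.

(2) Expand $V_x$ by (3.6). The error $O(N^{-3/2})$ is negligible.

In degree zero, $\bar V(\rho_x)=\bar V(\rho_*)+\chi\bar V''(\rho_*)m^2/(2N)+o(1/N)$. The constant drops out because $\sum g_x\to0$.

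In degree one, replacing each $\hat\Phi_N(\{x+y\})$ by $\hat\Phi_N(\{x\})$ costs $O(N^{-1/2})$ in total. The coefficients then add up to $\chi\bar V''(\rho_*)m/\sqrt N+o(N^{-1/2})$. Also $\sqrt N\hat\Phi_N(\{xN\})\to\mathbb E[a_x\Phi]$ in $L^2(0,1)$.

Higher degrees are covered by part (1), using $\sum_{|J|=2}v_J[\rho_*]=\chi\bar V''(\rho_*)/2$. ∎

### 5.2 Homogenization

Let $\mathcal G$ be the closure of $\{\nabla\Gamma_\psi\}$ for $\langle\!\langle\cdot,\cdot\rangle\!\rangle$. Let $\omega_J^*$ be the basis for $\nu_*$. We identify a function $U$ on finite subsets of $\mathbb Z$ with the formal series $\sum_JU(J)\omega^*_J$. By the irreducibility of $\mathsf S$, the squared norm of $\nabla U$ is comparable to
$$e(U)=\sum_{z=0}^{R-1}\sum_J|U(\sigma_zJ)-U(J)|^2.$$
The coefficients of $\Gamma_\psi$ are constant on singletons. So $e(Q+\Gamma_\psi)\ge e(Q)>0$, and hence $D>0$.

**Lemma 5.3.** *If $U$ is translation invariant and $e(U)<\infty$, then $\nabla U\in\mathcal G$.*

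*Proof.* Since $e$ is a sum over degrees, we may treat one degree $k$. For $k\le1$ we have $\nabla U=0$.

For $k\ge2$, $U$ is a function of the vector of gaps $y\in\mathbb Z_{\ge0}^{k-1}$. Changing one gap by one takes at most $k$ particle moves, and each move changes at most two gaps. So $e(U)$ is comparable to the nearest neighbor Dirichlet energy of $U$ on this orthant.

Let $c_n$ be the mean of $U$ on the shell $n\le|y|_\infty\le2n$. Let $h_n$ be a cutoff that falls linearly from $1$ to $0$ across the shell. By the Poincaré inequality on the shell, the energy of $U-h_n(U-c_n)$ is at most a constant times the energy of $U$ on $\{|y|_\infty\ge n\}$. This tends to zero. The function $h_n(U-c_n)$ has finite support in $y$, so it is of the form $\Gamma_\psi$. ∎

Now take $g=G'$. For a local function $\zeta(\eta,\eta')$ define
$$\ell_N(\zeta)=N^{1/2}\sum_xg_x\,\tfrac12E\Big[F_N\sum_{\eta'\ne\eta}\mathsf S_x(\eta,\eta')\,\nabla^\nu_xf_N\;\zeta_x\Big].$$

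**Lemma 5.4.** *Under the hypotheses of Proposition 5.1,*
$$\ell_N(\nabla Q)\to\chi Dp,\qquad p:=\chi^{-1/2}\int g\,\langle a_x'f+m'f,F\rangle\,dx.$$

*Proof.* It is enough to prove this along a subsequence of any given subsequence.

**Step 1: the form of the limit.** We show that, along a subsequence, there is $\mathsf e\in\mathcal G$ with
$$\ell_N(\zeta)\to\langle\!\langle p\nabla Q+\mathsf e,\zeta\rangle\!\rangle\quad\text{for all local }\zeta.\tag{5.3}$$
By (3.2),
$$F_N\nabla^\nu_xf_N=\nabla_x\Phi_N+N^{-3/2}\Phi_N(\eta')\big[\chi^{-1/2}(m'-\mathrm iG')\nabla_xQ+o(1)\big].$$
We may replace $\Phi_N(\eta')$ by $\Phi_N(\eta)$ at negligible cost. By the law of large numbers, the second term then contributes
$$\chi^{-1/2}\,\mathbb E[\Phi]\int g\,(m'-\mathrm iG')\,dx\;\langle\!\langle\nabla Q,\zeta\rangle\!\rangle.\tag{5.4}$$

The contribution of $\nabla_x\Phi_N$ at a site $x$ is a finite sum $\sum_{J\ne\emptyset}t_J(x)\hat\Phi_N(J+x)$, with coefficients smooth in the nearby densities. Replacing these densities by the constant $\rho_x$ costs $CN^{-1}\sum_{x,J}|\hat\Phi_N(J+x)|=O(N^{-1/2})$ in $\ell_N$.

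For a constant profile, the finite sum vanishes on functions that are symmetric in the window. It is therefore a combination of differences $\hat\Phi_N(\sigma_zJ+x)-\hat\Phi_N(J+x)$. Summed over $x$, the absolute values of these differences are $O(N^{-1/2})$. So we may further replace $\rho_x$ by $\rho_*$, again at cost $O(N^{-1/2})$. What remains is $\langle\!\langle\nabla U_N,\zeta\rangle\!\rangle$, where
$$U_N(J)=N^{1/2}\sum_xg_x\hat\Phi_N(J+x).$$

By Cauchy–Schwarz, $\sum_J|U_N(\sigma_zJ)-U_N(J)|^2\le C\mathcal D(\Phi_N)$ for every $z$. Subtract a constant in each degree and pass to a subsequence. Then $U_N$ converges pointwise to some $U$ with $e(U)<\infty$. Moreover,
$$U_N(J+1)-U_N(J)=N^{1/2}\sum_x(g_{x-1}-g_x)\hat\Phi_N(J+x).$$
For $|J|\ge2$ this tends to zero, by Lemma 5.2(1). For $|J|=1$ it tends to $p_0=\int g\,\mathbb E[a_x'\Phi]\,dx$. Lemma 5.3 now gives $\nabla U\in\chi^{-1/2}p_0\nabla Q+\mathcal G$. Add (5.4) and use $a_x'\Phi=F(a_x'f+\mathrm iG'f)$. This proves (5.3).

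**Step 2: the limit is orthogonal to $\mathcal G$.** Let $\psi$ be local with $\bar\psi(\rho_*)=0$, and put $\Psi=N^{-3/2}\sum_xg_x\psi_x$. Then $\|\Psi\|_{L^4}=O(1/N)$. Test the equation against $F_N\Psi$. This function is supported away from the ends, so $L_N$ acts on it as $S+\varepsilon A$. The term $E[\phi_NF_N\Psi]$ tends to zero.

For the symmetric part,
$$\nabla_x(F_N\Psi)=N^{-3/2}g_xF_N(\nabla\Gamma_\psi)_x+O_{L^2}(N^{-5/2}).$$
By (3.2) and (3.4), $\sum_x\|\nabla_x^\nu f_N\|=O(N^{-1/2})$. Hence (3.3) gives
$$-N^2E[f_NS(F_N\Psi)]=\ell_N(\nabla\Gamma_\psi)+o(1).$$

For the asymmetric part, $A(F_N\Psi)=F_NA\Psi+\Psi AF_N+O(N^{-2})$. We have $N^{3/2}A\Psi=\sum g_x(A\psi)_x$. By Assumption 1.1(b), the local function $A\psi$ has mean zero under every $\nu_\rho$. So Lemma 5.2(2) gives $N^{3/2}E[\Phi_NA\Psi]\to0$.

Taylor expansion, with $Q_2=\sum y^2\eta_y$, gives
$$N^{3/2}AF_N=\mathrm i\chi^{-1/2}F_N\Big[\sum_xG'_x(\mathsf AQ)_x+\frac1{2N}\sum_xG''_x(\mathsf AQ_2)_x\Big]+O(N^{-1/2}).\tag{5.5}$$
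Since $\int G'=0$, this has $L^4$ norm $O(N^{1/2})$. Therefore $N^{3/2}E[f_N\Psi AF_N]\to0$.

We conclude that $\ell_N(\nabla\Gamma_\psi)\to0$ for every $\psi$. So $p\nabla Q+\mathsf e$ is $p$ times the projection of $\nabla Q$ onto $\mathcal G^\perp$. By (1.3), its pairing with $\nabla Q$ equals $\chi Dp$. ∎

### 5.3 Proof of Proposition 5.1

We have $\nabla_xF_N=\mathrm i\chi^{-1/2}N^{-3/2}G'_xF_N\nabla_xQ+O(N^{-5/2})$ and $a_x'F=\mathrm iG'F$. By (3.3) and Lemma 5.4,
$$-N^2E[f_NSF_N]=\mathrm i\chi^{-1/2}\ell_N(\nabla Q)+o(1)\to D\int\langle a_x'f+m'f,a_x'F\rangle\,dx.$$
In (5.5), the second sum tends to zero by the law of large numbers, since $\int G''=0$. Apply Lemma 5.2(2) to the first sum, with $V=\mathsf AQ$ and $\bar V=j$. By (1.5),
$$-\varepsilon N^2E[f_NAF_N]\to D\beta\int\mathrm iG'\,\mathbb E\big[(a_x^2+2ma_x+m^2)(fF)\big]dx.$$
Expand by the Leibniz rule, using $a_xF=\mathrm iGF$, and integrate by parts in $x$:
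$$\int\mathrm iG'\,\mathbb E[a_x^2(fF)]=\int\big(\langle a_x^2f,a_x'F\rangle-\langle a_x'f,a_x^2F\rangle\big),$$
$$\int2\mathrm iG'm\,\mathbb E[a_x(fF)]=\int\big(2m\langle a_xf,a_x'F\rangle-m'\langle f,a_x^2F\rangle\big).$$
In the first identity, the term $\int G'G^2$ vanishes. Adding the two limits and dividing by $2D$ gives $-E[f_N\mathcal L_NF_N]\to\mathcal E(f,F)$. The left side equals $E[\phi_NF_N]$, which tends to $\langle\phi,F\rangle$. ∎

## 6. Uniqueness for the limiting equation

### 6.1 The resolvent

**Proposition 6.1.** *If $w$ is small and $\gamma$ is large, the only $f\in\mathbb H$ satisfying $\gamma\langle f,F\rangle+\mathcal E(f,F)=0$ for all exponentials $F$ is $f=0$.*

*Proof.* We may take $f$ real. By (5.2), $\mathcal E$ couples only chaoses whose orders differ by at most two. For $g,h\in\mathbb H$ in chaoses of order at most $k$,
$$|\mathcal E(g,h)|\le C\sqrt{k+1}\,\|g\|_1\|h\|_1.\tag{6.1}$$
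Replace $G$ by $zG$ and expand in powers of $z$. The equation then holds when $F$ has kernel $G^{\otimes k}$. Such kernels span a dense subspace of the symmetric functions in $H_0^1((0,1)^k)$. So the equation holds for every $F\in\mathbb H$ with finitely many chaos components.

For real $F$ of this kind, the first square bracket of (5.1) cancels in $\mathcal E(F,F)$. Integration by parts gives
$$2\mathcal E(F,F)=\int\|a_x'F\|^2+\int(m'+\beta m^2)\langle F,a_x'F\rangle-\beta\int m'\big(\|a_xF\|^2+\langle F,a_x^2F\rangle\big).$$
The middle term is at most $C\|F\|\|F\|_1$ in absolute value.

Consider the last term on $[0,w]$, where $|m'|\le C_0/w$. By (5.2), $\int_0^w\|a_xF\|^2\le w^2\|F\|_1^2$. Put $h_z=m'\mathbf 1_{[z,w]}$. Then
$$\int_0^wm'\langle F,a_x^2F\rangle\,dx=\int_0^w\langle a(h_z)^*F,a_z'F\rangle\,dz,$$
and
$$\|a(h_z)^*F\|^2=\|h_z\|^2\|F\|^2+\|a(h_z)F\|^2\le C_0w^{-1}\big(\|F\|^2+w^2\|F\|_1^2\big).$$
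The layer $[1-w,1]$ is treated in the same way. So the last term is at most $C_0w\|F\|_1^2+C_0\|F\|\|F\|_1$ in absolute value. For small $w$ and large $\gamma$,
$$\gamma\|F\|^2+\mathcal E(F,F)\ge\tfrac14\|F\|_1^2.$$

Let $f_k$ be the chaos components of $f$, and test the equation with $F=f_{\le k}$. By (6.1),
$$\tfrac14\|f_{\le k}\|_1^2\le|\mathcal E(f_{>k},f_{\le k})|\le C\sqrt{k+3}\sum_{|i-k|\le2}\|f_i\|_1^2.$$
Since $\sum_i\|f_i\|_1^2<\infty$, the right side has lower limit zero. Hence $f=0$. ∎

Fix $w$ small enough for Proposition 6.1, and for Proposition 4.2 applied both to our model and to ASEP. For large $\gamma$, let $\mathcal K^N_\gamma=\gamma(\gamma-\mathcal L_N^*)^{-1}$. This operator preserves positivity and means. By (4.1),
$$\|\mathcal K_\gamma^N\phi\|\le2\|\phi\|,\qquad\|\mathcal K_\gamma^N\phi\|_1^2\le C\gamma\|\phi\|^2.\tag{6.2}$$
Lemma 3.1 and Propositions 5.1 and 6.1 now give the following.

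**Corollary 6.2.** *If $\phi_N\to\phi$, then $\mathcal K_\gamma^N\phi_N\to\mathcal K_\gamma\phi$. Here $f=\mathcal K_\gamma\phi$ is the unique solution in $\mathbb H$ of*
$$\gamma\langle f,F\rangle+\mathcal E(f,F)=\gamma\langle\phi,F\rangle\quad\text{for all exponentials }F.$$
*The operator $\mathcal K_\gamma$ satisfies (6.2), and it preserves positivity and means. It depends only on $\gamma$, $\beta$ and $m$.*

### 6.2 The stationary solution

We use one result about open ASEP. For $L=1$ it also follows from [CK] and [DGR].

**Proposition 6.3** ([SY, Theorem 1.4]). *Fix $L>0$ and $u',v'\in\mathbb R$. Put $q=e^{-2/\sqrt n}$, $\alpha=(1+q^{u'})^{-1}$ and $\alpha'=(1+q^{v'})^{-1}$. Consider ASEP on $\lfloor nL\rfloor$ sites, with jump rates $1$ to the right and $q$ to the left. At the left end, particles enter at rate $\alpha$ and exit at rate $q(1-\alpha)$. At the right end, they exit at rate $\alpha'$ and enter at rate $q(1-\alpha')$.*

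*Under the stationary law, the process $n^{-1/2}\sum_{i\le nx}(2\eta_i-1)$ converges on $[0,L]$ to $B_1$. Here $(B_1,B_2)$ is a pair of independent standard Brownian motions, reweighted by*
$$\Big(\int_0^Le^{-(B_1-B_2)}\Big)^{-u'-v'}e^{-v'(B_1(L)-B_2(L))}.$$

Put $H(x)=\int_0^xm+X(\mathbf 1_{[0,x]})$ and
$$r=\mathcal R(H)\exp\Big(-X(m)-\tfrac12\int m^2\Big).$$
By the Cameron–Martin formula, $H$ has law $\mu_{\beta,u,v}$ under $r\,d\mathbb P$.

**Proposition 6.4.** *The function $r$ is the only fixed point of $\mathcal K_\gamma$ with mean one.*

*Proof.* Suppose $\beta>0$. Divide the rates in Proposition 6.3 by $1+q$. The resulting system is in our class, with canonical reservoirs and
$$R=1,\qquad\varepsilon=\frac{1-q}{1+q},\qquad j(\rho)=\rho(1-\rho),\qquad\rho_*=D=\tfrac12.$$
With $N=\lfloor nL\rfloor$, its parameters are $\beta=\sqrt L$, $u=\beta u'$ and $v=\beta v'$. After rescaling to $[0,1]$, its limiting height function has law (1.2). For $\beta<0$, exchange particles and holes.

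By Corollary 4.3, the stationary densities of this ASEP have a subsequential limit. By Corollary 6.2, the limit is a fixed point of $\mathcal K_\gamma$. Testing against exponentials and using Proposition 6.3 identifies it as $r$.

For uniqueness, suppose $\mathcal K_\gamma f=f$ with $f$ real. Then $\mathcal K_\gamma|f|\ge|f|$, and both sides have the same mean. So $|f|$ is also fixed. The real fixed points thus form a closed vector lattice contained in $\mathbb H$.

Let $f$ be such a fixed point with mean one, and put $\Omega=\{f>r\}$. Then
$$r\mathbf 1_\Omega=\lim_{n\to\infty}\min\big(r,n(f-r)^+\big)$$
is a fixed point, so it lies in $\mathbb H$.

Fix $G\in C_c^\infty(0,1)$. A function with square integrable Malliavin derivative agrees almost everywhere with a continuous function on almost every line $t\mapsto X+tG$. By (1.2), $r$ is continuous and strictly positive on such lines. Hence $\mathbf 1_\Omega$ is essentially constant on almost every line.

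So $\Omega$ is invariant under a dense set of Cameron–Martin shifts, and it has probability $0$ or $1$. Since $\mathbb Ef=\mathbb Er$, we conclude that $f=r$. ∎

## 7. Proof of Theorem 1.3

**Proof of part (1).** Let $f_N=d\pi_N/d\nu$. By Corollary 4.3 and Lemma 3.1, this sequence is precompact. Since $\mathcal K_\gamma^Nf_N=f_N$, every limit point is a fixed point of $\mathcal K_\gamma$ with mean one. Proposition 6.4 gives $f_N\to r$.

Put $r_N=\mathcal R(H_N)\,d\nu_*/d\nu$, with both measures restricted to $\{1,\dots,N\}$. The left side of (1.6) is $E|f_N-r_N|$.

The functional $\mathcal R$ is continuous and bounded by $Ce^{C\|H\|_\infty}$. Under $\nu$, the likelihood ratio $d\nu_*/d\nu$ and the variable $e^{C\|H_N\|_\infty}$ have bounded moments of every order. So $r_N$ is bounded in $L^2(\nu)$.

Let $T$ be a trigonometric polynomial, with lattice version $T_N$. By Donsker's theorem, the law of $(r_N,T_N)$ under $\nu$ converges to that of $(r,T)$. Hence $E|r_N-T_N|\to\mathbb E|r-T|$. By Lemma 3.1, $\|f_N-T_N\|\to\|r-T\|$. Therefore
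$$\limsup_NE|f_N-r_N|\le2\|r-T\|.$$
The right side can be made arbitrarily small, which proves (1.6). Convergence in $C([0,1])$ follows from Donsker's theorem under $\nu_*$.

**Proof of part (2).** Let $P_t^N=e^{t\mathcal L_N^*}$. By (4.1), $\|P^N_t\|\le e^{Ct}$. We claim that there are operators $P_t$, depending only on $\beta$ and $m$, such that $\phi_N\to\phi$ implies $P_t^N\phi_N\to P_t\phi$, locally uniformly in $t$.

First let $\phi_N=\mathcal K^N_\gamma\psi_N$ with $\psi_N\to\psi$. Then $P^N_t\phi_N=\mathcal K_\gamma^NP_t^N\psi_N$ is bounded in $\|\cdot\|_1$, locally uniformly in $t$. It is also locally Lipschitz in $t$, uniformly in $N$, because $\mathcal L_N^*\phi_N$ is bounded. So these paths are precompact. By Corollary 6.2, every limit has Laplace transform $s^{-1}\mathcal K_s\phi$ for large $s$. The limit is therefore unique.

By (6.2), $\gamma^{-1}\mathcal E(\mathcal K_\gamma\psi,F)\to0$ as $\gamma\to\infty$, so $\mathcal K_\gamma\psi\to\psi$ weakly. The ranges of the $\mathcal K_\gamma$ thus span a dense subspace, and the claim extends to all $\phi$.

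For exponentials $F^1,\dots,F^k$ and times $t_1<\dots<t_k$, the stationary joint characteristic function is
$$E\Big[F^k_N\,P^N_{t_k-t_{k-1}}\big(\cdots F_N^2\,P^N_{t_2-t_1}(F_N^1f_N)\big)\Big].$$
By the claim and Lemma 3.1(2), it converges to a limit that is the same for every model in the class. The one-time laws of $H_N$ are tight by part (1), and the variables $\int G\,dH$ determine $H$. This proves convergence of the finite-dimensional distributions.

For $\beta=1$, stationary open ASEP converges to the Hopf–Cole solution started from $\mu_{1,u,v}$. This is shown in [CK, Sections 3 and 5], using [CS, P1], and it identifies the common limit.

**Proof of part (3).** Part (1) holds along arbitrary sequences of parameters with convergent scaled values. So, for each $K$, the bounded Lipschitz distance between the law of $H_N$ and $\mu_{\beta_N,u,v}$ tends to zero uniformly over $\beta_N\in[1,K]$. By a diagonal argument, this remains true with $K$ replaced by a sequence $K_N\to\infty$.

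As $\beta\to\infty$,
$$\Big(\int_0^1e^{-\beta(H-B)}\Big)^{-1/\beta}\to e^{\min(H-B)},$$
and the left side stays between $e^{-\|H-B\|_\infty}$ and $e^{\|H-B\|_\infty}$. Dominated convergence in (1.2) completes the proof. ∎
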